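# The sharp opening angle for uniqueness of asymptotically conical self-shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a self-shrinker of any dimension and codimension is determined by any smooth piece of its asymptotic cone whose link contains a compact metric ball of radius $\pi/4$. Nothing is assumed about the geometry of this piece, or about the asymptotics in other directions. The constant $\pi/4$ is optimal. This extends L. Wang's theorem for regular cones and Y. Liu's theorem for cylindrical cones. We also show that the shrinker is the Borel sum of a formal series computed from the cone, and that it inherits the continuous symmetries of the cone, including translations.

## 1. Introduction

An $n$-dimensional submanifold of $\mathbb R^N$, $N>n\ge2$, is a *self-shrinker* if $\mathbf H+\frac12X^\perp=0$.

### Previous results

Wang [Wa] proved that two properly embedded self-shrinking hypersurface ends asymptotic to the same regular cone coincide. Here *regular* means that the link is smooth and compact. Bernstein [Be] gave an elliptic proof, and Khan [Kh] treated immersions and higher codimension.

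For cones with non-isolated singularities, the strongest result I know is due to Liu [Li, Theorems 1.1 and 1.2]. Let $\mathcal C$ be a regular cone, and write points of $\mathcal C\times\mathbb R^k$ as $(y,z)$. Liu proves that two connected, properly embedded ends coincide if their blow-downs converge locally smoothly to $\mathcal C\times\mathbb R^k$ on all of $\{y\ne0\}$. The proof uses the product structure to obtain a Carleman estimate on $\{|z|<\sqrt{15}\,|y|\}$.

A related linear problem is backward uniqueness for the heat operator with bounded lower-order coefficients in a Euclidean circular cone. An example of Escauriaza shows that it fails for opening angles below $90^\circ$; see [LS]. Carleman estimates establish it above $109.5^\circ$ [LS], above $99^\circ$ [WW], and in the plane above about $95^\circ$ [Rü].

For self-shrinkers we obtain the exact threshold $90^\circ$, on arbitrary cones.

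### New results

Let $\omega:\Omega\to S^{N-1}$ be a smooth immersion of a connected $(n-1)$-manifold without boundary. Give $\Omega$ the induced metric, which need not be complete. The *cone over $\Omega$* is the immersion $X_0(\rho,\theta)=\rho\,\omega(\theta)$, $\rho>0$. Denote its normal space by $\mathcal N_\theta$.

**Definition.** A *shrinking graph over $\Omega$* is a smooth map $u(\sigma,\theta)\in\mathcal N_\theta$ with the following properties.

* Its domain is open in $\mathbb R\times\Omega$ and, for each compact $Q\subset\Omega$, contains a set $[\sigma_Q,\infty)\times Q$.
* As $\sigma\to\infty$, $u$ and all its derivatives tend to zero, locally uniformly on $\Omega$.
* The map $F=e^\sigma(\omega+u)$ is an immersed self-shrinker.

Two such graphs *agree near infinity* if, for each compact $Q$, they agree on $Q$ for all large $\sigma$. A self-shrinker is *asymptotic to the cone over $\Omega$* if an open part of it is parametrized by a shrinking graph. This is the usual locally smooth convergence of blow-downs, required only of one sheet and only over $\Omega$.

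The shrinker equation has a unique formal solution $\sum_{j\ge1}a_j(\theta)e^{-2j\sigma}$. Each $a_j(\theta)$ is computed from finitely many derivatives of $\omega$ at $\theta$ (see §2).

**Theorem A.** *Suppose that for some $p\in\Omega$,*
$$\{\theta\in\Omega:\ \operatorname{dist}_\Omega(p,\theta)\le\pi/4\}\quad\text{is compact.}\tag{$*$}$$

1. *Any two shrinking graphs over $\Omega$ agree near infinity.*
2. *Let $u$ be a shrinking graph and let $\theta$ be near $p$. Then $\mathcal B(s,\theta)=\sum_j a_j(\theta)s^j/j!$ converges near $s=0$ and continues analytically along $[0,\infty)$. For large $\sigma$,*
$$u(\sigma,\theta)=\frac1t\int_0^\infty e^{-s/t}\,\mathcal B(s,\theta)\,ds,\qquad t=e^{-2\sigma}.$$
3. *Every Killing field of $\mathbb R^N$ tangent to the cone is tangent to every connected self-shrinker asymptotic to it.*

**Corollary B.** *Assume $(*)$, and let $M_1,M_2$ be connected self-shrinkers asymptotic to the cone over $\Omega$. If both are properly embedded in the same open subset of $\mathbb R^N$, or both are complete and immersed, then they have the same image.*

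For ends with boundary on a sphere, apply this to their interiors. Condition $(*)$ is automatic when $\Omega$ is compact, which recovers uniqueness for regular cones. It also holds on a component of the regular link of *any* closed cone having a regular ray that makes an angle greater than $\pi/4$ with every singular ray.

**Corollary C.** *Let $\mathcal C$ be the cone over a closed, connected, immersed link, and let $\kappa>1$. Then Theorem A and Corollary B apply to the cone*
$$(\mathcal C\times\mathbb R^k)\cap\{|z|<\kappa|y|\}.$$
*A connected self-shrinker that is properly embedded in $\mathbb R^N$ and asymptotic to this cone splits as $M'\times\mathbb R^k$, where $M'$ is a self-shrinker asymptotic to $\mathcal C$.*

Liu's theorems are the embedded case with $\kappa=\infty$. The splitting in [Li, Corollary 1.3] also assumes that a complete shrinker asymptotic to $\mathcal C$ exists. Here its existence is a conclusion.

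**Theorem D (sharpness).**

1. *Let $n=2$, and let $\Omega$ be any open arc of length at most $\pi/2$. If there is one shrinking graph over $\Omega$, then there is a continuum of them, no two of which agree near infinity.*
2. *For all $m,k\ge1$, there is such a continuum of hypersurface graphs over the sector $\{|z|<|y|\}$ of $\mathbb R^m\times\mathbb R^k$. (For $m=1$, take the component $y>0$.)*

Thus a shrinking surface is determined by its cone over an open arc **if and only if** the arc is longer than $\pi/2$. In part 2 with $m=1$, the link is an open ball of radius $\pi/4$. So the constant in $(*)$ cannot be lowered in any dimension or codimension. Likewise, uniqueness of graphs in Corollary C fails for $\kappa=1$. These examples are defined only over their sectors, and I do not claim that they extend to complete shrinkers.

### Idea of the proof

The model equation is $u_{\sigma\sigma}+\Delta_\Omega u=\frac12e^{2\sigma}u_\sigma$. If $u$ is holomorphic in $\sigma+i\beta$, it becomes
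$$u_{\beta\beta}-\Delta_\Omega u+\tfrac12e^{2\sigma}(\sin2\beta-i\cos2\beta)\,u_\beta=0 .$$
This is a wave equation of speed one, and its large coefficient is a damping term for $0\le\beta\le\pi/2$. Under $(*)$ we can therefore continue $u$, near $p$, slightly beyond $|\beta|=\pi/4$. In the variable $t=e^{-2(\sigma+i\beta)}$ this covers a half-disc, which is what Borel summation requires. No Carleman estimate is used.

For the linear heat equation, the link between Borel summability and analytic continuation goes back to Lutz, Miyake and Schäfke [LMS].

## 2. The equation and analyticity of the link

Let $\Pi(\theta)$ be the orthogonal projection onto $\mathcal N_\theta$. For a $C^1$-small normal graph, let $P$ be the projection onto $\mathcal N_\theta$ whose kernel is the tangent space of the graph. Use the product connection on $\mathbb R\times\Omega$, with index $0$ for $\sigma$.

The metric induced by $F=e^\sigma(\omega+u)$ is $e^{2\sigma}h$, where
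$$h_{00}=1+|u+u_\sigma|^2,\qquad h_{0i}=\langle u+u_\sigma,u_i\rangle,\qquad h_{ij}=\langle\omega_i+u_i,\omega_j+u_j\rangle.\tag{2.1}$$
The shrinker equation is $P(e^{-2\sigma}h^{\alpha\beta}\nabla^2_{\alpha\beta}F+\frac12F)=0$. Since $F=F_\sigma-e^\sigma u_\sigma$, we have $PF=-e^\sigma u_\sigma$. So the equation is equivalent to
$$\tfrac12e^{2\sigma}u_\sigma=h^{00}u_{\sigma\sigma}+2h^{0i}Pu_{\sigma i}+h^{ij}P\nabla^2_{ij}u+b,\tag{2.2}$$
where
$$b=P\big[h^{00}(\omega+u+2u_\sigma)+2h^{0i}(\omega_i+u_i)+h^{ij}\nabla^2_{ij}\omega\big].$$
The quantities $h,P,b$ depend only on $\theta$ and the $1$-jet of $u$. At the zero jet, $h$ is the product metric, $P=\Pi$, and $b=H:=\Pi\Delta_\Omega\omega$.

Put $t=e^{-2\sigma}$. Then $\partial_\sigma=-2t\partial_t$, and the left side of (2.2) is $-\partial_tu$. Substituting $u=\sum_{j\ge1}a_jt^j$ gives $a_1=-H$ and determines $a_{j+1}$ from $a_1,\dots,a_j$. This is the formal solution in Theorem A.

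Let $M$ be the image of a shrinking graph $u$. Then $\sqrt t\,M$ is the normal graph over the cone of
$$U(x,t)=\rho\,u(\log\rho-\tfrac12\log t,\ \theta),\qquad x=(\rho,\theta).\tag{2.3}$$
This family moves by time-reversed mean curvature flow. In local coordinates and a local normal frame, every such family of small normal graphs satisfies
$$\partial_tU=\mathcal F(x,U,DU,D^2U):=-P\big(g^{\alpha\beta}\partial_{\alpha}\partial_\beta(X_0+U)\big),\tag{2.4}$$
where $g$ is the induced metric.

**Lemma 1.** *Suppose there is a shrinking graph $u$ over $\Omega$. Then $\Omega$ has a real-analytic structure for which $\omega$ is analytic. For each $\theta_0$ there are a complex neighbourhood $\mathbb D$ of $x_0=(1,\theta_0)$ and $t_0>0$ such that $U$ extends to a smooth function on $\mathbb D\times[0,t_0]$, holomorphic in $x$, with $U(\cdot,0)=0$.*

*Proof.* We use the parameter trick of Angenent [An], localized as in [EPS].

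Near $X_0(x_0)$ and for small $t$, write our sheet of $\sqrt t\,M$ as the graph of a function $f(\cdot,t)$ over a ball $B_{2r}$ in the tangent plane of the cone. Then
$$f_t+a^{ij}(Df)f_{ij}=0,\qquad (a^{ij})=(\delta_{ij}+\langle f_i,f_j\rangle)^{-1}.\tag{2.5}$$
As $t\to0$, $f(\cdot,t)$ converges smoothly to the graph function of the cone. By (2.5), $f$ is smooth on $B_{2r}\times[0,t_1]$ for some $t_1>0$.

Let $Q=\bar B_r\times[0,t_1]$. Since time is reversed, its parabolic boundary consists of the lateral boundary and the face $t=t_1$. Choose a smooth function $\chi$ that vanishes near the parabolic boundary and equals $1$ on $\{0\}\times[0,t_1/2]$. For small $\xi\in\mathbb R^n$, put
$$f^\xi(y,t)=f(y+\chi(y,t)\xi,\ t).$$
Changing variables in (2.5) gives an equation $\mathcal P(\xi,f^\xi)=0$. The operator $\mathcal P$ is rational in $\xi$ and the derivatives of its argument, with smooth coefficients. It is the operator in (2.5) when $\xi=0$, and also near the parabolic boundary.

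Let $\mathcal X\subset C^{2+\alpha,1+\alpha/2}(Q)$ consist of the functions vanishing on the parabolic boundary. Let $\mathcal Y\subset C^{\alpha,\alpha/2}(Q)$ consist of those vanishing on the corner $\partial B_r\times\{t_1\}$. For $w\in\mathcal X$, the derivatives $w_t,Dw,D^2w$ vanish on this corner. Hölder spaces are Banach algebras, so $(\xi,w)\mapsto\mathcal P(\xi,f+w)$ is an analytic map from a neighbourhood of $0$ in $\mathbb R^n\times\mathcal X$ to $\mathcal Y$.

Its $w$-derivative at $0$ is a parabolic system with scalar principal part. This is an isomorphism $\mathcal X\to\mathcal Y$: the principal part is an isomorphism by Schauder theory [LSU, Ch. IV], the first-order coupling is compact, and the $L^2$ energy estimate gives injectivity.

The map $\xi\mapsto f^\xi-f\in\mathcal X$ is continuous, so it is analytic by the analytic implicit function theorem. Hence $f(\xi,t)=f^\xi(0,t)$ is a power series in $\xi$ converging in $C^1([0,t_1/2])$. This extends $f$ to a fixed complex ball. On a smaller ball the extension satisfies (2.5), and is therefore smooth in $t$.

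Taking $t=0$ shows that the cone is analytic. So is its transverse intersection with the unit sphere.

Finally, take an analytic normal frame $\nu_\mu$. The components $c_\mu$ of $U$ are characterized by
$$X_0(x)+\sum c_\mu\nu_\mu(x)\in\operatorname{graph}f(\cdot,t).$$
This equation is holomorphic in $(x,c)$, smooth in $t$, and nondegenerate in $c$ at $(x,c,t)=(x_0,0,0)$. The implicit function theorem completes the proof. ∎

In particular, $\mathcal F$ is analytic in analytic coordinates and frames. Also, over each relatively compact subset of $\Omega$, $u$ is analytic for large $\sigma$.

### A first-order system

Let $E_a=\nabla\omega^a$, $1\le a\le N$, be the gradients of the coordinate functions. These analytic vector fields satisfy $\sum_aE_a\otimes E_a=g_\Omega^{-1}$. Thus they span $T\Omega$, we have $\sum_a(E_a\psi)^2=|\nabla\psi|^2$ for every function $\psi$, and $\sum_aE_a^2-\Delta_\Omega$ has order at most one.

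Regard $u$ as $\mathbb R^N$-valued and put $\mathbf j=(u,u_\sigma,E_1u,\dots,E_Nu)$. We write $R_l$ and $R_l^a$ for vector- and matrix-valued analytic functions of $(\theta,\mathbf j)$ that vanish to order at least $l$ at $\mathbf j=0$.

By (2.1), $h^{00}=1+O(|\mathbf j|^2)$. Differentiating $u=\Pi u$ gives
$$\Pi\Delta u=\Delta u-2\nabla\Pi\cdot\nabla u-(\Delta\Pi)u .$$
Dividing (2.2) by $h^{00}$ therefore yields
$$u_{\sigma\sigma}+\sum_aE_a^2u+H=\tfrac12e^{2\sigma}u_\sigma+\sum_aR_1^aE_a\mathbf j+R_1+e^{2\sigma}R_3 .$$

With $t=e^{-2\sigma}$, define
$$V=(u,v,q_1,\dots,q_N),\qquad v=u_\sigma-2tH,\qquad q_a=E_au .$$
Then $\partial_\sigma u=v+2tH$, $\ \partial_\sigma q_a=E_av+2tE_aH$, and $\frac12e^{2\sigma}u_\sigma-H=v/(2t)$. Hence
$$\partial_\sigma V=\sum_a(J^a+R_1^a)E_aV+\frac1{2t}\mathsf QV+R_1+\frac1tR_3 .\tag{2.6}$$
In this system:

* $R_l$ and $R_l^a$ are now analytic in $(\theta,t,V)$ and vanish to order at least $l$ at $(t,V)=0$;
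* $\mathsf Q$ is the constant orthogonal projection onto the $v$-component;
* $J^aV$ has $v$-component $-q_a$, has $q_a$-component $v$, and has all other components zero.

The matrices $J^a$ are constant, real and skew-symmetric, and
$$\Big\|\sum_a\xi_aJ^a\Big\|\le|\xi|\qquad(\xi\in\mathbb R^N).\tag{2.7}$$

## 3. Holomorphic Cauchy problems

We use the standard theory of quasilinear symmetric hyperbolic systems [Ta, Ch. 16, §§1–2]. On a closed $d$-manifold, consider
$$\partial_\tau V=SV+B(\tau,x,V),\qquad S=\sum_iS^i(\tau,x,V)\,\partial_i,$$
with smooth coefficients and Hermitian matrices $S^i$. Fix an integer $\ell>d/2+1$.

Smooth data give a unique smooth local solution, which depends smoothly on smooth parameters. The solution persists as long as its $H^\ell$ norm stays bounded and its values stay in a compact subset of the domain of the coefficients. While $\|V\|_{H^\ell}$ is below a small fixed constant,
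$$\Big|\frac d{d\tau}\|V\|_{H^\ell}^2-2\operatorname{Re}\langle B,V\rangle_{H^\ell}\Big|\le C\|V\|^2_{H^\ell}.\tag{3.1}$$
Here $C$ is controlled by finitely many $(x,V)$-derivatives of the $S^i$, and is independent of $B$. We apply this theory to compactly supported problems by embedding a neighbourhood of the support in a closed manifold.

The next lemma is a version of Garabedian's method [Ga, Ch. 16] for making a holomorphic system symmetric hyperbolic. Let $Z_a$ be holomorphic vector fields spanning $T^{1,0}$ of a complex manifold. Let $A^a(\tau,x,V)$ and $B(\tau,x,V)$ be smooth, and holomorphic in $(x,V)$. Put
$$S=\sum_a\big(A^aZ_a+(A^a)^*\bar Z_a\big).\tag{3.2}$$
For every real function $\Xi$, the matrix
$$S(d\Xi)=\sum_a\big(A^aZ_a\Xi+(A^a)^*\bar Z_a\Xi\big)$$
is Hermitian. So $S$ has Hermitian coefficients in real coordinates.

**Lemma 2.** *Let $\Xi(\tau,x)$ be locally Lipschitz with $\{\Xi\ge0\}$ compact, and put $\mathcal G=\{\Xi>0\}$. Let $V$ be a smooth solution of $\partial_\tau V=SV+B$ near $\{\Xi\ge0\}$. Evaluate the coefficients of $S$ at $V$, and suppose that*
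$$\operatorname{sgn}(\tau)\,\partial_\tau\Xi+\|S(d\Xi)\|\le0\quad\text{a.e. on }\mathcal G.\tag{3.3}$$

*(a) Let $W$ be smooth near $\{\Xi\ge 0\}$, with $|\partial_\tau W-SW|\le C|W|$ on $\mathcal G$ and $W=0$ on $\mathcal G\cap\{\tau=0\}$. Then $W=0$ on $\mathcal G$. The same holds for a tuple $W$ on which $S$ acts diagonally.*

*(b) If $V$ is holomorphic in $x$ on $\mathcal G\cap\{\tau=0\}$, then it is holomorphic in $x$ on $\mathcal G$. In particular, it solves $\partial_\tau V=\sum A^aZ_aV+B$ there.*

*Proof.* (a) For $\tau>0$, integration by parts and (3.3) give
$$\begin{aligned}\frac d{d\tau}\int\Xi_+^2|W|^2&\le C\int\Xi_+^2|W|^2+2\int\Xi_+\big\langle(\partial_\tau\Xi-S(d\Xi))W,W\big\rangle\\&\le C\int\Xi_+^2|W|^2 .\end{aligned}$$
Apply Gronwall's inequality. The case $\tau<0$ is symmetric.

(b) Put $W_b=\bar Z_bV$ and apply $\bar Z_b$ to the equation. We have $[\bar Z_b,Z_a]=0$, and $[\bar Z_b,\bar Z_a]$ is a smooth combination of the $\bar Z_c$. Since $A^a$ and $B$ are holomorphic, the $\bar Z_b$-derivatives of $A^a(\tau,x,V)$ and $B(\tau,x,V)$ are linear in $W_b$. The derivative of $(A^a)^*$ multiplies $W_a$. So the tuple $(W_b)$ satisfies the hypotheses of (a). ∎

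## 4. Analytic continuation in the radius

Let $\Omega^{\mathbb C}$ be a complexification of the analytic manifold $\Omega$ [WB]. We also write $\theta$ for its points. The following proposition is the main step.

**Proposition 3.** *Let $u$ be a shrinking graph over $\Omega$. Let $\psi\in C^\infty(\Omega)$ satisfy $\psi<\pi/2$ and $|\nabla\psi|<1$, and suppose $\{\psi\ge0\}$ is compact. Then there are constants $\sigma_0,C$ and an open set $\mathcal G\subset\mathbb R\times\Omega^{\mathbb C}$ containing*
$$\{(\beta,\theta)\in\mathbb R\times\Omega:\ |\beta|<\psi(\theta)\}$$
*with the following property. The function $u$ extends holomorphically to*
$$\{(\sigma+i\beta,\theta):\ \sigma>\sigma_0,\ (\beta,\theta)\in\mathcal G\},$$
*and the extension satisfies $|u|\le Ce^{-2\sigma}$.*

*Proof.* **Step 1: set-up.** Let $\Omega'\Subset\Omega$ be an open neighbourhood of $\{\psi\ge0\}$. In a smooth tubular neighbourhood of $\Omega$ in $\Omega^{\mathbb C}$, let $\varrho$ be the squared norm on the fibres. Extend $\psi$ to be constant on the fibres. Let $\mathcal O$ be the tube $\{\varrho<\delta\}$ over $\Omega'$.

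For small $\delta$, the $E_a$ extend to holomorphic vector fields $Z_a$ spanning $T^{1,0}\mathcal O$. The coefficients $R_l,R_1^a$ in (2.6) extend to bounded holomorphic functions for $\theta\in\mathcal O$ and $(t,V)$ near $0$.

We have $u(\sigma,\theta)=U((1,\theta),e^{-2\sigma})$. So by Lemma 1 and compactness, after decreasing $\delta$, the function $V(\sigma,\cdot)$ extends holomorphically to $\mathcal O$ for all large $\sigma$. The extension is smooth in $\sigma$ and satisfies $|V|\le Ce^{-2\sigma}$. By the identity theorem, it solves (2.6) with $Z_a$ in place of $E_a$.

The real vector fields $\hat E_a=Z_a+\bar Z_a$ restrict to $E_a$ on $\Omega$. In particular they are tangent to $\Omega$, so $\hat E_a\varrho$ vanishes to second order there. Decreasing $\delta$ again, we find $\eta,C_0>0$ such that on $\mathcal O$,
$$\Big(\sum_a(\hat E_a\psi)^2\Big)^{1/2}\le1-\eta,\qquad\Big(\sum_a(\hat E_a\varrho)^2\Big)^{1/2}\le C_0\varrho .\tag{4.1}$$

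Fix $\Lambda>\pi/(2\delta)$. Then $\{\psi\ge\Lambda\varrho\}$ is compact in $\mathcal O$. Choose a real function $\chi\in C_c^\infty(\mathcal O)$ equal to $1$ near this set. None of these choices depends on $\sigma$.

**Step 2: a uniform existence time.** Fix a large $\sigma$, and put $\varepsilon=e^{-2\sigma}$ and $t=\varepsilon e^{-2i\beta}$. Define $S$ by (3.2) with $A^a=i(J^a+R^a_1)$. Consider the symmetric hyperbolic system
$$\partial_\beta\mathcal V=\chi S\mathcal V+\frac i{2t}\mathsf Q\mathcal V+i\chi\Big(R_1+\frac1tR_3\Big),\qquad\mathcal V|_{\beta=0}=\chi V(\sigma,\cdot),\tag{4.2}$$
with coefficients evaluated at $(\theta,t,\mathcal V)$.

Put $\ell=n+1$ and $y(\beta)=\|\mathcal V\|_{H^\ell}$. Cauchy estimates give $y(0)\le C\varepsilon$. Since $\mathsf Q$ is a constant orthogonal projection,
$$2\operatorname{Re}\Big\langle\frac i{2t}\mathsf Q\mathcal V,\mathcal V\Big\rangle_{H^\ell}=-\frac{\sin2\beta}{\varepsilon}\,\|\mathsf Q\mathcal V\|^2_{H^\ell}.$$
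For $|\beta|\le\pi/2$, this term can only decrease $y$ as $|\beta|$ increases.

While $y$ is small, the product and composition estimates in $H^\ell$ give $\|\chi R_l\|_{H^\ell}\le C(\varepsilon+y)^l$. Hence (3.1) yields
$$\frac{d\,y^2}{d|\beta|}\le Cy(\varepsilon+y)+C\varepsilon^{-1}y(\varepsilon+y)^3,$$
with $C$ independent of $\varepsilon$. So $Y=1+y^2/\varepsilon^2$ satisfies
$$\frac{dY}{d|\beta|}\le CY+C\varepsilon Y^2,\qquad Y(0)\le C .$$
As long as $\varepsilon Y\le1$, this gives $Y\le Y(0)e^{C\pi}$. For small $\varepsilon$, a continuity argument now shows that the solution exists for $|\beta|\le\pi/2$, with
$$\sup|\mathcal V|\le Cy\le C\varepsilon.\tag{4.3}$$
It is smooth in $(\sigma,\beta,\theta)$.

**Step 3: holomorphy in $\theta$.** Put
$$\Xi=\psi-|\beta|-\Lambda e^{C_0|\beta|}\varrho,\qquad\mathcal G=\{\Xi>0\}\subset\mathbb R\times\mathcal O .$$
The set $\{\Xi\ge0\}$ is compact and lies in $\{|\beta|<\pi/2\}$, and $\chi=1$ near it. The matrices $iJ^a$ are Hermitian. So by (4.3),
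$$S(d\Xi)=\sum_aiJ^a\,\hat E_a\Xi+O(\varepsilon).$$
Using (2.7) and (4.1), we obtain
$$\begin{aligned}\operatorname{sgn}(\beta)\,\partial_\beta\Xi+\|S(d\Xi)\|&\le-1-C_0\Lambda e^{C_0|\beta|}\varrho+(1-\eta)+C_0\Lambda e^{C_0|\beta|}\varrho+C\varepsilon\\&=-\eta+C\varepsilon .\end{aligned}$$
This is negative for $\sigma>\sigma_0$, if $\sigma_0$ is large. By Lemma 2(b), $\mathcal V$ is holomorphic in $\theta$ on $\mathcal G$. There it satisfies
$$\partial_\beta\mathcal V=i\Big[\sum_a(J^a+R^a_1)Z_a\mathcal V+\frac1{2t}\mathsf Q\mathcal V+R_1+\frac1tR_3\Big].\tag{4.4}$$

**Step 4: holomorphy in $\sigma+i\beta$.** Put $W=(\partial_\beta-i\partial_\sigma)\mathcal V$. Comparing (4.4) with (2.6) shows that $W=0$ on $\mathcal G\cap\{\beta=0\}$.

The operator $\partial_\beta-i\partial_\sigma$ annihilates $t=e^{-2(\sigma+i\beta)}$, and the coefficients of (4.4) are holomorphic in $(t,\mathcal V)$. Applying this operator to (4.4) gives
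$$\partial_\beta W=\sum_aA^aZ_aW+O(|W|),$$
where the implied constant may depend on $\sigma$. Also $\bar Z_aW=0$ on $\mathcal G$, so $\sum_aA^aZ_aW=SW$. By Lemma 2(a), $W=0$ on $\mathcal G$.

Thus $\mathcal V$ satisfies the Cauchy–Riemann equations in all variables. Its first component is the required extension, and (4.3) is the required bound. ∎

## 5. Borel summation and uniqueness

We use the following form of Watson's theorem, due to Nevanlinna and Sokal [So].

> Let $\varphi$ be holomorphic in the disc $\{\operatorname{Re}(1/t)>1/t_0\}$. Suppose that $|\varphi(t)-\sum_{j<q}c_jt^j|\le C^{q+1}q!\,|t|^q$ for all $q\ge0$ and all $t$ in the disc. Then $\mathcal B(s)=\sum c_js^j/j!$ converges near $0$ and continues analytically along $[0,\infty)$. Moreover, $\varphi(t)=t^{-1}\int_0^\infty e^{-s/t}\mathcal B(s)\,ds$ in the disc.

This disc is contained in the half-disc $T=\{|t|<t_0,\ \operatorname{Re}t>0\}$.

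**Lemma 4.** *Let $\mathbb D$ be a polydisc centred at $x_0$. Let $U$ be a holomorphic solution of (2.4) on $\mathbb D\times T$ with $|U|\le C|t|$. After shrinking $\mathbb D$ and $t_0$, each $U(x,\cdot)$ satisfies the hypothesis of the Nevanlinna–Sokal theorem, with coefficients determined by $\mathcal F$ alone. Consequently, there is at most one such solution.*

*Proof.* Shrink $\mathbb D$ and $t_0$ so that $\mathbb D$ has radius at most $1$ and the $2$-jet $I=(U,DU,D^2U)$ is uniformly small on $\mathbb D\times T$. This is possible by Cauchy estimates.

Let $d(x)$ be the distance to $\partial\mathbb D$ in the maximum norm. We use Nagumo's norms $\|g\|_m=\sup d^m|g|$, a standard tool for Gevrey estimates, taking the maximum over components. They satisfy
$$\|g_1g_2\|_{m+m'}\le\|g_1\|_m\|g_2\|_{m'},\qquad\|g\|_{m+1}\le\|g\|_m,\qquad\|\partial_ig\|_{m+1}\le e(m+1)\|g\|_m .$$
The last inequality is Cauchy's estimate on a disc of radius $d(x)/(m+1)$.

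Fix $t\in T$. Let $U_j=\partial_t^jU(\cdot,t)/j!$, and let $I_j$ be its $2$-jet. Expand
$$\mathcal F(x,I_0(x)+w)=\sum_\alpha\mathcal F_\alpha(x)w^\alpha .$$
Cauchy estimates give $\sum_{|\alpha|=q}\sup|\mathcal F_\alpha|\le C_1^{q+1}$, with $C_1$ independent of $t$. Write $[\tau^j]$ for the coefficient of $\tau^j$. Equation (2.4) says that
$$(j+1)U_{j+1}=[\tau^j]\sum_\alpha\mathcal F_\alpha\Big(\sum_{i\ge1}I_i\tau^i\Big)^\alpha .\tag{5.1}$$

Put $\gamma_j=\|I_j\|_{2j}/j!$ and $\gamma(\tau)=\sum_{j\ge1}\gamma_j\tau^j$. Since $i_1!\cdots i_q!\le(i_1+\dots+i_q)!$, equation (5.1) gives
$$(j+1)\|U_{j+1}\|_{2j}\le j!\,[\tau^j]\frac{C_1}{1-C_1\gamma(\tau)} .$$
Also $\|I_{j+1}\|_{2j+2}\le4e^2(j+1)^2\|U_{j+1}\|_{2j}$. Hence
$$\gamma_{j+1}\le[\tau^j]\frac{4e^2C_1}{1-C_1\gamma(\tau)} .$$
By induction, $\gamma$ is majorized by the solution of
$$\hat\gamma=\frac{4e^2C_1\tau}{1-C_1\hat\gamma},\qquad\hat\gamma(0)=0,$$
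which is analytic near $\tau=0$. So on the polydisc of half the radius, $|U_j|\le C^{j+1}j!$, uniformly for $t\in T$.

As $t\to0$ in $T$, we have $U_0\to0$. By (5.1) and induction, each $U_j$ converges locally uniformly to a limit $\hat U_j$ determined by $\mathcal F$. Taylor's formula on the segment $[0,t]$ now gives
$$\Big|U(x,t)-\sum_{j<q}\hat U_j(x)t^j\Big|\le C^{q+1}q!\,|t|^q .$$
By the Nevanlinna–Sokal theorem, two such solutions agree on an open set. They therefore agree on all of $\mathbb D\times T$. ∎

**Proof of Theorem A.** By $(*)$ and local compactness, the closed ball about $p$ of some radius $L\in(\pi/4,\pi/2)$ is compact. Mollification and a partition of unity give a smooth function $\tilde d$ with
$$|\tilde d-\operatorname{dist}(p,\cdot)|<\delta,\qquad|\nabla\tilde d|<1+\delta .$$
For small $\delta$, the function $\psi=(L-\delta-\tilde d)/(1+\delta)$ satisfies the hypotheses of Proposition 3, and $\psi(p)>\pi/4$.

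Let $u$ be a shrinking graph. For some $\beta_0>\pi/4$, the set $\mathcal G$ contains the product of $[-\beta_0,\beta_0]$ and a complex neighbourhood of $p$. If $\rho$ is complex and near $1$, and $t\in T$, then
$$|\operatorname{Im}(\log\rho-\tfrac12\log t)|<\beta_0 .$$
So for a small polydisc $\mathbb D$ about $x_0=(1,p)$ and small $t_0$, formula (2.3) extends $U$ holomorphically to $\mathbb D\times T$, with $|U|\le C|t|$. The extension solves (2.4) by the identity theorem. Hence Lemma 4 applies.

At $\rho=1$, the Taylor series of $U$ in $t$ is the formal solution $\sum a_jt^j$. This proves part 2.

In particular, two shrinking graphs agree for $\theta$ near $p$ and large $\sigma$. If $\Omega'\Subset\Omega$ is a connected open set containing $p$, both graphs are analytic on some set $(\sigma_1,\infty)\times\Omega'$. So they agree there. This proves part 1.

For part 3, let $X\mapsto RX+\mathbf b$ be a Killing field tangent to the cone, with flow $\Phi_\lambda$. It induces an analytic local flow $\phi_\lambda$ on the cone. Near $x_0$, the time-reversed mean curvature flow $\Phi_\lambda(\sqrt t\,M)$ is the normal graph of
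$$U^\lambda(x,t)=d\Phi_\lambda\,U(\phi_{-\lambda}x,t).$$
For small $\lambda$, this function satisfies the hypotheses of Lemma 4 on a fixed smaller polydisc. So $U^\lambda=U$, and the Killing field is tangent to our sheet of $\sqrt t\,M$ near $X_0(x_0)$ for all small $t$.

Rescale. At each point $X$ of some open subset of $M$, the vector $\sqrt t\,RX+\mathbf b$ is tangent to $M$ for an interval of values of $t$. Hence $RX$ and $\mathbf b$ are both tangent there. Self-shrinkers are real analytic [Mo], so these fields are tangent everywhere on a connected $M$. ∎

**Proof of Corollary B.** By Theorem A, $M_1$ and $M_2$ share an open piece.

In the embedded case, let $D\subset M_1$ be the set of points near which they coincide. It is nonempty and open. A limit point $X\in M_1$ of $D$ lies in $M_2$, by properness. Local analytic defining functions of $M_2$ vanish on an open subset of a connected neighbourhood of $X$ in $M_1$, hence on that whole neighbourhood. The dimensions agree, so $X\in D$. Thus $D=M_1$. By symmetry, $M_1=M_2$.

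In the complete case, consider the geodesics of $M_1$ and $M_2$ starting at a point of the common piece with the same velocity. They are analytic curves in $\mathbb R^N$ that agree initially, hence for all time. By the Hopf–Rinow theorem, these geodesics cover both manifolds. ∎

**Proof of Corollary C.** The function $\arctan(|z|/|y|)$ is the spherical distance to $\{z=0\}$, so it is $1$-Lipschitz on the link. The closed ball of radius $\pi/4$ about a point with $z=0$ therefore lies in the part $\{|z|\le|y|\}$ of the link. This part is compact because $\kappa>1$. So $(*)$ holds.

By Theorem A(3), the constant vector fields in the $\mathbb R^k$ directions are tangent to $M$. If $M$ is properly embedded in $\mathbb R^N$, it is invariant under their flows. So $M=M'\times\mathbb R^k$. Restricting the shrinking graph to $z=0$ shows that $M'$ is asymptotic to $\mathcal C$. ∎

## 6. Sharpness: proof of Theorem D

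As in Escauriaza's linear example, we start from a holomorphic function that decays very fast in a right-angled sector. We use it as Cauchy data along the central ray. The angle now plays the role of time.

**Reduction to two variables.** In part 1, parametrize $\Omega=(-L,L)$ by arclength, so $L\le\pi/4$. Let $u_0$ be the given graph. By Lemma 1, we can write normal fields in an analytic orthonormal frame.

In part 2, first take $k=1$, and put $L=\pi/4$ and $u_0=0$. Parametrize the link by $(\alpha\cos\theta,\sin\theta)$, with $\alpha\in S^{m-1}$ and $|\theta|<L$. We look for graphs independent of $\alpha$.

In both cases (2.2) is equivalent to an elliptic system
$$h^{00}u_{\sigma\sigma}+2h^{01}u_{\sigma\theta}+h^{11}u_{\theta\theta}+\tilde b=\tfrac12e^{2\sigma}u_\sigma .\tag{6.1}$$
Its coefficients are analytic functions of $\theta$ and $V=(u,u_\sigma,u_\theta)$, and $h^{\alpha\beta}=\delta^{\alpha\beta}$ at $V=0$. Solving for $u_{\theta\theta}$ gives
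$$\partial_\theta V=A(\theta,V)\,\partial_\sigma V+B_0(\theta,V)+e^{2\sigma}B_1(\theta,V).\tag{6.2}$$
Here $A(\theta,0)(V_1,V_2,V_3)=(0,V_3,-V_2)$, so $\|A(\theta,0)\|=1$.

The first two rows of (6.2) are $\partial_\theta V_1=V_3$ and $\partial_\theta V_2=\partial_\sigma V_3$. They preserve the constraint $V_2=\partial_\sigma V_1$. So a solution of (6.2) satisfying this constraint at $\theta=0$ gives a solution of (6.1).

**The Cauchy problem.** Write $\zeta=\sigma+i\beta$. Fix $0<r_1<r_2<r_3<L$. For large real $s$, put
$$D_i=\{(\zeta,\theta)\in\mathbb C\times\mathbb R:\ |\zeta-s|+|\theta|<r_i\}.$$
The jet $V^0$ of $u_0$ extends to a solution of (6.2) on $D_3$ that is holomorphic in $\zeta$ and is $O(e^{-2s})$. In part 2 this is trivial. In part 1 it follows from Cauchy estimates and Proposition 3, applied with $\psi=L-\sqrt{\theta^2+\delta^2}$ for small $\delta$.

The equation for $w=V-V^0$ has the form
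$$\partial_\theta w=A(\theta,V^0+w)\,\partial_\zeta w+G(\theta,\zeta,w).\tag{6.3}$$
The function $G$ is holomorphic in $(\zeta,w)$ and vanishes at $w=0$. It is bounded by $Ce^{2s}$ for $w$ in a fixed small ball.

For a fixed real vector $c$, put
$$\phi_c(\zeta)=c\,\exp(-\zeta e^{2\zeta}).$$
We have $\operatorname{Re}(\zeta e^{2\zeta})=e^{2\sigma}(\sigma\cos2\beta-\beta\sin2\beta)$, and $r_3<\pi/4$. So for some $c_1>0$ and all large $s$,
$$|\phi_c|\le\exp(-c_1se^{2s})\qquad\text{on }|\zeta-s|<r_3 .$$

Choose a real cutoff $\chi$ that is supported in $D_3$, equals $1$ near $\bar D_2$, and is even in $\beta$. Take it to depend on $s$ only by translation. Solve the symmetric hyperbolic system
$$\partial_\theta w=\chi\big(A\,\partial_\zeta w+A^*\partial_{\bar\zeta}w+G\big),\qquad w|_{\theta=0}=\chi\cdot(\phi_c,\phi_c',0).\tag{6.4}$$
While $w$ is small, (3.1) gives
$$\Big|\frac d{d\theta}\|w\|_{H^3}^2\Big|\le Ce^{2s}\|w\|_{H^3}^2 .$$
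For large $s$, the solution therefore exists for $|\theta|\le r_3$, and
$$\|w\|_{H^3}\le C\exp\big((C-c_1s)e^{2s}\big).\tag{6.5}$$

Apply Lemma 2(b) with
$$\Xi=r_2-|\zeta-s|-\frac{r_2}{r_1}|\theta| .$$
Condition (3.3) holds for large $s$, because $\|S(d\Xi)\|\le\|A\|=1+o(1)<r_2/r_1$. So $w$ is holomorphic in $\zeta$ and solves (6.3) on $\{\Xi>0\}$, which contains $D_1$.

The function $\overline{w(\bar\zeta,\theta)}$ also solves (6.4). By uniqueness, $w$ is real for real $\zeta$. Let $w_1$ be its first component. Then $u_0+w_1$ is a real solution of (6.1) on the diamond $\{|\sigma-s|+|\theta|<r_1\}$, with Cauchy data
$$u=u_0+\phi_c,\qquad u_\theta=\partial_\theta u_0\qquad\text{on }\theta=0.\tag{6.6}$$

**Patching.** These solutions are analytic, since (6.1) is an analytic elliptic system [Mo]. If two of the diamonds meet, their intersection is convex and meets $\{\theta=0\}$. On that line, (6.1) and (6.6) determine all derivatives. So the two solutions agree on the intersection.

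Now let $r_1\uparrow L$, and for each $r_1$ let $s$ range over all sufficiently large values. We obtain a single solution $u_c$, whose domain contains a set $[\sigma_Q,\infty)\times Q$ for each compact $Q\subset(-L,L)$.

By (6.5), Cauchy estimates and (6.3), all derivatives of $u_c-u_0$ decay faster than any power of $e^{-\sigma}$, locally uniformly in $\theta$. So $u_c$ is a shrinking graph. By (6.6), graphs with different values of $c$ do not agree near infinity.

This proves part 1, and part 2 for $k=1$. For $k>1$, take the product with $\mathbb R^{k-1}$ and restrict from $\{|z_1|<|y|\}$ to $\{|z|<|y|\}$. On the smaller sector $|(y,z_1)|$ is comparable to $|(y,z)|$, so the required decay persists. ∎
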